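\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,a4wide}
\let\eps\varepsilon
\newcommand{\Gnp}{G_{n,p}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Exp}{\mathbb E}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{The bandwidth theorem in random graphs with optimal leftover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that an adversary deletes at most a $(1/k-\gamma)$-proportion of the edges at each vertex of $\Gnp$. We determine, up to a constant factor, how many vertices must be left uncovered if the remaining graph is to contain every $k$-colourable graph with maximum degree $\Delta$ and sublinear bandwidth. For bipartite graphs this number has order $n^{3-2\Delta}p^{1-\Delta^2}$ from $p\approx n^{-2/(\Delta+1)}$ up to $p\approx n^{-(2\Delta-3)/(\Delta^2-2)}$, and it is zero from there on. Both thresholds are optimal up to constant factors. Earlier results of this type required $p\gg(\log n/n)^{1/\Delta}$.
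\end{abstract}

\maketitle

\section{Introduction and results}

A random graph keeps many of its large subgraphs even when an adversary deletes a fixed proportion of the edges at every vertex. In this paper we ask how close to spanning these subgraphs can be.

Call a spanning subgraph $G$ of $\Gamma$ \emph{$\alpha$-residual} if $\deg_G(v)\ge\alpha\deg_\Gamma(v)$ for all $v$. Statements about all residual subgraphs are statements about local resilience in the sense of Sudakov and Vu~\cite{SV}. The \emph{bandwidth} of a graph is the least $b$ such that, in some ordering of the vertices, adjacent vertices are at most $b$ places apart. We write $\cH_k^b(m,\Delta)$ for the class of $k$-colourable graphs with $m$ vertices, maximum degree at most $\Delta$ and bandwidth at most $b$.

B\"ottcher, Kohayakawa and Taraz~\cite{BKT} proved that if $p\ge C(\log n/n)^{1/\Delta}$, then asymptotically almost surely (a.a.s.) every $(\frac12+\gamma)$-residual subgraph of $\Gnp$ contains all graphs in $\cH_2^{\beta n}((1-\eta)n,\Delta)$. Our first result gives the right range of $p$ for this theorem and the right number of uncovered vertices, which we call the \emph{leftover}.

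\begin{theorem}\label{thm:bip}
For all $\gamma>0$ and $\Delta\ge2$ there are $\beta,C>0$ such that a.a.s.\ every $(\frac12+\gamma)$-residual subgraph $G$ of $\Gnp$ has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $p\ge Cn^{-2/(\Delta+1)}$, then $G$ contains all graphs in $\cH_2^{\beta n}(m,\Delta)$ with $m\le n-Cn^{3-2\Delta}p^{1-\Delta^2}$.
\item If $p\ge Cn^{-(2\Delta-3)/(\Delta^2-2)}$, then $G$ contains all graphs in $\cH_2^{\beta n}(n,\Delta)$.
\end{enumerate}
\end{theorem}

Part (a) comes from a result that applies to every chromatic number and is sensitive to the individual graph. For graphs $F$ and $H$ put
\[
\ell_F:=n^{3-v(F)}p^{1-e(F)},\qquad
\ell(H):=\max\big(\{1/p\}\cup\{\ell_F\colon F\subseteq H,\ e(F)\ge2\}\big).
\]
Up to a constant, $\ell_F$ is the expected number of edges of $\Gnp$ divided by the expected number of copies of $F$ at one vertex. For a triangle it equals $p^{-2}$.

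\begin{theorem}\label{thm:main}
For all $k,\Delta\ge2$ and $\gamma,\eps>0$ there are $\beta,C>0$ such that the following holds a.a.s.\ for $p\ge n^{-1+\eps}$. Every $(1-\frac1k+\gamma)$-residual subgraph of $\Gnp$ contains every $H\in\cH_k^{\beta n}(m,\Delta)$ such that $m\le n-C\ell(H)$ and
\begin{equation}\label{eq:slack}
n^{v(F)}p^{e(F)}\ge n^{\eps v(F)}\quad\text{for all }F\subseteq H.
\end{equation}
\end{theorem}

If $p\ge n^{-2/(\Delta+1)}$, then~\eqref{eq:slack} holds automatically with $\eps=1/(\Delta+1)$. The condition is therefore void in all our results on the classes $\cH_k^{\beta n}(m,\Delta)$. For some individual graphs, such as powers of cycles, it costs a factor $n^{O(\eps)}$ in the smallest admissible $p$, and we have not been able to remove it. The next theorem shows that $\ell_F$ is the right quantity.

\begin{theorem}\label{thm:lower}
Let $F$ be a graph in which no vertex meets all edges, and let $\gamma,\eps>0$. There is $c>0$ such that if $p\ge n^{-1+\eps}$ and $1/p\le s\le c\min\{n,\ell_F\}$, then a.a.s.\ $\Gnp$ has a $(1-\gamma)$-residual subgraph in which $s$ vertices lie in no copy of $F$.
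\end{theorem}

Take $F=K_{\Delta,\Delta}$ and let $H$ consist of disjoint copies of $F$. We see that both thresholds in Theorem~\ref{thm:bip}, and the leftover at every $p$ between them, are optimal up to constant factors. In particular the leftover drops from order $1/p$ to zero within a constant factor of the second threshold. For more colours we obtain the following.

\begin{corollary}\label{cor}
For all $k\ge3$, $\Delta\ge2$ and $0<\gamma<1/k$ there are $\beta,c,C>0$ such that the following holds a.a.s.\ for $n^{-2/(\Delta+1)}\le p\le c$. Let $\ell^*$ be the maximum of $\ell_F$ over all $k$-colourable $F$ with $\Delta(F)\le\Delta$, $e(F)\ge2$ and $v(F)\le2\Delta$. Every $(1-\frac1k+\gamma)$-residual subgraph of $\Gnp$ contains all graphs in $\cH_k^{\beta n}(n-C\ell^*,\Delta)$, and some such subgraph misses a graph in $\cH_k^{\beta n}(n-c\min\{n,\ell^*\},\Delta)$.
\end{corollary}

Section~\ref{sec:back} discusses earlier work and Section~\ref{sec:obs} proves Theorem~\ref{thm:lower}. The main proof is prepared in Sections~\ref{sec:lemmas} and~\ref{sec:random} and carried out in Section~\ref{sec:proof}. The remaining sections prove the main lemmas.

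\section{Background}\label{sec:back}

The case $p=1$ is the bandwidth theorem of B\"ottcher, Schacht and Taraz~\cite{BST}, in which neither the minimum degree can be lowered nor the bandwidth condition dropped. Huang, Lee and Sudakov~\cite{HLS} extended it to constant $p$ and observed that triangles force a leftover of order $p^{-2}$. Allen, B\"ottcher, Ehrenm\"uller and Taraz~\cite{ABET} reached $p\gg(\log n/n)^{1/\Delta}$ for all $k$, with leftover $O(p^{-2})$ in general and zero for bipartite graphs. Their proof, like the recent resilience theorem in~\cite{ABKN}, rests on the sparse blow-up lemma~\cite{ABHKP}, which needs this bound on $p$. Table~\ref{tab} compares the bipartite results.

\begin{table}[ht]
\begin{tabular}{|l|l|c|}\hline
\textbf{Lower bound on $p$}&\textbf{Leftover}&\textbf{Reference}\\\hline
$(\log n/n)^{1/\Delta}$&$\eta n$&\cite{BKT}\\\hline
$(\log n/n)^{1/\Delta}$&$0$&\cite{ABET}\\\hline
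$n^{-2/(\Delta+1)}$&$n^{3-2\Delta}p^{1-\Delta^2}$&Theorem~\ref{thm:bip}(a)\\\hline
$n^{-(2\Delta-3)/(\Delta^2-2)}$&$0$&Theorem~\ref{thm:bip}(b)\\\hline
\end{tabular}
\medskip
\caption{Resilience for bipartite graphs (constant factors are omitted).}\label{tab}
\end{table}

Smaller $p$ has been reached for special graphs. For tilings with a fixed graph $F$, Nenadov and \v Skori\'c~\cite{NS} obtained leftover $O(p^{-m_2(F)})$ down to $p=Cn^{-1/m_2(F)}$, where $m_2$ is the $2$-density. Truji\'c~\cite{Tr} settled cycle factors, and his result contains the case of $C_4$-factors in Theorem~\ref{thm:bip}(b).

Our method builds on three recent papers. Campos and Cheng~\cite{CC} combined a container lemma of Campos and Samotij~\cite{CS} with the argument of Park and Pham~\cite{PP}. They obtained containers for hypergraphs of large uniformity with only polylogarithmic losses. Campos, Dahia, Marciano and Mota~\cite{CDMM} used these to find monochromatic bounded degree graphs on $cn$ vertices in coloured random graphs. Campos, Morris, Morris and Riordan~\cite{CMMR} proved spanning universality of $\Gnp$, without an adversary, within a factor $n^{\eps}$ of the $2$-density threshold.

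The plan of finding a copy of $H$ that avoids a family of forbidden subgraphs is that of~\cite{CDMM,CMMR}. Setting edges aside to cover exceptional vertices appears in~\cite{CMMR}, and our container lemma is a variant of the one in~\cite{CC}. We add three ingredients: a bound without logarithmic loss for small forbidden subgraphs, a blow-up lemma that avoids forbidden subgraphs, and a way of covering exceptional vertices that fails for only $O(\ell(H))$ of them.

\section{Obstructions and extremal graphs}\label{sec:obs}

Throughout, $n$ is large, we omit immaterial roundings, and $V$ is the vertex set of $\Gamma=\Gnp$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use a bound of Erd\H os and Tetali~\cite{ET}. If a random set with independent elements contains in expectation at most $\mu$ members of a family, then it contains $t$ pairwise disjoint members with probability at most $\mu^t/t!$.

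Fix a set $S$ of $s$ vertices and put $\mu:=sn^{v(F)-2}p^{e(F)}\le cnp$. Let $K$ be large in terms of $\gamma$, and let $c$ be small in terms of $K$ and $F$. A.a.s.\ all degrees are $(1+o(1))np$. We delete edges in three rounds.

First, for each $w\notin S$ with more than $Ksp$ neighbours in $S$, delete all edges between $w$ and $S$. Since $sp\ge1$, Markov's inequality shows that a given edge is present and deleted with probability at most $2p/K$. These events are independent for the edges at a fixed vertex of $S$. By Chernoff's inequality and $s\le cn$, a.a.s.\ no vertex loses more than $\gamma np/4$ edges.

Second, take a maximal family of edge-disjoint copies of $F$ with at least two vertices in $S$, and delete their edges. Each vertex lies in $O(\mu)$ such copies in expectation, so a.a.s.\ none loses more than $\gamma np/4$ edges.

Third, among the remaining copies with exactly one vertex in $S$, take a maximal family in which no two share an edge outside $S$. Delete their edges outside $S$. Condition on the edges meeting $S$. After the first round, vertices in $S$ have degree at most $2np$, and the others have at most $Ksp$ neighbours in $S$. Hence each $w\notin S$ lies in $O(K\mu)$ of these copies in expectation, and again a.a.s.\ no vertex loses more than $\gamma np/4$ edges. Every copy considered has an edge outside $S$, so no copy meeting $S$ survives.
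\end{proof}

The exponent in Theorem~\ref{thm:bip}(b) is the reciprocal of $\lambda:=(\Delta^2-2)/(2\Delta-3)$. Note that $\lambda\ge\max\{2,(\Delta+1)/2\}$.

\begin{proposition}\label{prop}
Let $F$ be bipartite with $\Delta(F)\le\Delta$ and $v(F)\ge4$. Then $e(F)-2\le\lambda(v(F)-3)$. If two vertices in different classes are non-adjacent, then $e(F)-1\le\lambda(v(F)-3)$.
\end{proposition}

\begin{proof}
Write $v=v(F)$. For $4\le v\le2\Delta$ we have $v^2/4-2\le\lambda(v-3)$, by convexity and the two endpoints. This gives both claims. For $v>2\Delta$ use $e(F)\le\Delta\lfloor v/2\rfloor$ and $\lambda(v-3)=\Delta^2-2+\lambda(v-2\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}(a) and Corollary~\ref{cor} from the other results]
Let $p\ge n^{-2/(\Delta+1)}$. If $\Delta(F)\le\Delta$ and $v(F)\ge2\Delta$, then $\ell_F\le n^3p\,(np^{\Delta/2})^{-v(F)}\le\ell_{K_{\Delta,\Delta}}$. So Theorem~\ref{thm:main} gives the first half of the corollary. We have $\ell^*\ge p^{-2}$, whereas $\ell_F\le1/p$ if one vertex meets all edges of $F$. Hence Theorem~\ref{thm:lower} applies to a graph $F$ attaining $\ell^*$, and disjoint copies of $F$ give the second half.

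If $F$ is bipartite on $v\in[4,2\Delta]$ vertices, then $\ell_F\le n^{3-v}p^{1-v^2/4}$. This bound is log-convex in $v$, and at $v=4$ it is at most $1/p$ unless $\Delta=2$. Thus $\ell(H)\le\max\{1/p,\ell_{K_{\Delta,\Delta}}\}$ for bipartite $H$. Whenever Theorem~\ref{thm:bip}(b) does not apply we have $1/p=O(\ell_{K_{\Delta,\Delta}})$, and (a) follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Main lemmas}\label{sec:lemmas}

Suppose that a residual subgraph $G$ does not contain $H$. We set aside a small subgraph $G_0$ of $G$. The container lemma then replaces $G$ by a dense graph $D$ and a family of \emph{conflicts}, such that every copy of $H$ in $D\cup G_0$ contains a conflict. We reach a contradiction by constructing a copy that contains none. Vertices of low degree in the dense model are covered with edges of $G_0$, and the rest of $H$ is embedded with two partition lemmas and a blow-up lemma.

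A \emph{down-set} is a family of sets that is closed under taking subsets.

\begin{lemma}[Container lemma]\label{lem:cont}
For every integer $L\ge2$ there is $K_L$ such that the following holds for all $\delta,q\in(0,1)$ and every down-set $\cI$ on a sufficiently large $N$-set $E$. To each $I\in\cI$ one can assign $T\subseteq I$ with $|T|\le K_LqN/\delta$, and to $T$ one can assign sets $E'_T\subseteq E_T\subseteq E$ and a family $\cF_T$ of sets of size at least $2$, such that
\begin{enumerate}[label={\rm(C\arabic*)}]
\item $I\subseteq E_T$ and $|E_T\setminus E'_T|\le\delta N$,
\item\label{C2} every subset of $E'_T$ that is not in $\cI$ contains a member of $\cF_T$,
\item\label{C3} the number of $j$-sets in $\cF_T$ is at most $K_LNq^{1-j}$ for $j\le L$, and at most $(N^{6/L}/q)^j$ for $j>L$.
\end{enumerate}
\end{lemma}

An \emph{$(\eps,d)$-regular} pair is an $\eps$-regular pair of density at least $d$. It is \emph{super-regular} if, in addition, every vertex is adjacent to at least a $d$-proportion of the other side. Let $R'$ be the graph on $[r]\times[k]$ formed by the $r$ cliques $\{a\}\times[k]$, which we call \emph{blocks}. The next lemma is a weak form of~\cite[Lemma~6]{BST}.

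\begin{lemma}[Lemma for $D$]\label{lem:D}
For all $k\ge2$ and $\gamma>0$ there is $d>0$ such that for every $\eps>0$ there is $r_1$ with the following property. If $D$ has $n$ vertices and $\delta(D)\ge(1-\frac1k+\gamma)n$, then for some $r\le r_1$ there are a graph $R\supseteq R'$ on $[r]\times[k]$ and a partition of $V(D)$ into clusters $V_i$, $i\in V(R)$, such that
\begin{enumerate}[label={\rm(D\arabic*)}]
\item\label{D1} $\delta(R)>(k-1)r$, and $(a,j)$ is adjacent to $(a+1,j')$ whenever $a<r$ and $j\ne j'$,
\item $n/(2kr)\le|V_i|\le2n/(kr)$, and the sizes of the clusters in a block differ by at most $1$,
\item the partition is $(\eps,d)$-regular on $R$ and $(\eps,d)$-super-regular on $R'$.
\end{enumerate}
\end{lemma}

The matching lemma for $H$ is a simplified version of one in~\cite{BST}. We include a short proof in Section~\ref{sec:H}.

\begin{lemma}[Lemma for $H$]\label{lem:H}
For all $k,r$ and $\xi>0$ there is $\beta>0$ such that the following holds. Let $R\supseteq R'$ satisfy~\ref{D1}, and let $s_1,\dots,s_r\ge0$ sum to $1$. Every $k$-colourable $n$-vertex graph $H$ of bandwidth at most $\beta n$ has a homomorphism $f$ to $R$ with $|f^{-1}(a,j)|=s_an/k\pm\xi n$ for all $(a,j)$, such that all but $\xi n$ vertices have all their edges mapped to $R'$.
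\end{lemma}

The last main lemma extends the blow-up lemma~\cite{KSS}. We regard a partial map $\alpha$ as a set of pairs, and say that it \emph{involves} the vertices of its domain and its image.

\begin{lemma}[Conflict-free blow-up lemma]\label{lem:BL}
For all $\Delta\ge2$ and $d>0$ there are $\eps,\kappa>0$ such that the following holds for all large $m$. Let $R'\subseteq R$ be any graphs with $\Delta(R')\le\Delta$. Let $D$ have a partition $(V_i)$ that is $(\eps,d)$-regular on $R$ and $(\eps,d)$-super-regular on $R'$. Let $\Delta(H)\le\Delta$, and let $f\colon H\to R$ be a homomorphism with $m\le|f^{-1}(i)|=|V_i|\le10m$ for all $i$. For each $x\in V(H)$ let $I_x\subseteq V_{f(x)}$ satisfy $|I_x|\ge d|V_{f(x)}|$.

Call $x$ \emph{ordinary} if its edges are mapped to $R'$ and $I_y=V_{f(y)}$ for all $y\in\{x\}\cup N(x)$. Suppose that all but $\eps m$ vertices of each $f^{-1}(i)$ are ordinary. Let $\cA$ be a family of non-empty partial injections from $V(H)$ to $V(D)$ such that
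\begin{equation}\label{eq:local}
\sum_{\alpha\in\cA\text{ involving }o}(\kappa/m)^{|\alpha|}\le1/\kappa
\qquad\text{for every }o\in V(H)\cup V(D).
\end{equation}
Then $H$ has an embedding into $D$ that maps each $x$ into $I_x$ and extends no member of $\cA$.
\end{lemma}

\section{Neighbourhoods in random graphs}\label{sec:random}

We begin with the usual union bound over containers.

\begin{lemma}\label{lem:union}
For every $\delta\in(0,1)$ there is $\sigma\in(0,\delta)$ such that the following holds if $pN$ is large. Let $X$ be a $p$-random subset of an $N$-set $E$, and let a set $Y(T_1,T_2)\subseteq E$ be given for all $T_1,T_2\subseteq E$. With probability at least $1-e^{-\sigma pN}$, all $T_1,T_2\subseteq X$ of size at most $\sigma pN$ satisfy $|X\cap Y(T_1,T_2)|\le p|Y(T_1,T_2)|+\delta pN$.
\end{lemma}

\begin{proof}
By Chernoff's inequality, a fixed pair with $|T_1\cup T_2|=j$ lies in $X$ and violates the bound with probability at most $p^je^{-\delta^2pN/12}$. Moreover $\sum_{j\le2\sigma pN}3^j\binom Njp^j\le e^{O(\sigma\log(1/\sigma))pN}$.
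\end{proof}

For an oriented graph $P$, a function $h\colon V^2\to[-1,1]$ and $Y\subseteq V$, let $h_P(Y)$ be the sum of $\prod_{xy\in E(P)}h(\varphi(x),\varphi(y))$ over all injections $\varphi\colon V(P)\to Y$. We say that $h$ \emph{vanishes at} $v$ if $h(v,\cdot)=h(\cdot,v)=0$.

\begin{lemma}[Neighbourhood lemma]\label{lem:nbhd}
For all $\Delta$ and $\delta,\eps>0$ there is $K$ such that a.a.s.\ $\Gnp$ with $p\ge n^{-1+\eps}$ has the following properties.
\begin{enumerate}[label={\rm(N\arabic*)}]
\item\label{N1} All degrees are $(1+o(1))np$.
\item\label{N2} For every $Y\subseteq V$, all but $K/p$ vertices $v$ satisfy $|N(v)\cap Y|=p|Y|\pm\delta np$.
\item\label{N3} For all $v$ and $b\le\Delta$, all but $\delta(np)^b$ of the $b$-subsets of $N(v)$ have at most $K(1+np^b)$ common neighbours.
\item\label{N4} Let $P$ be an arc or an oriented $4$-cycle, and let $b=v(P)$. For every $h$, all but $K/p^2$ of the vertices $v$ at which $h$ vanishes satisfy $h_P(N(v))\le p^bh_P(V)+\delta(np)^b$.
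\end{enumerate}
\end{lemma}

\begin{proof}
Chernoff's inequality gives~\ref{N1}. It also shows, for fixed $Y$ and a fixed set $U$ of $K/(2p)$ vertices, that $\sum_{v\in U}|N(v)\cap Y|$ deviates from $p|U||Y|$ by $\delta|U|np$ with probability at most $e^{-2n}$. This gives~\ref{N2}.

For~\ref{N3} expose $\Gamma-v$. If its degrees are at most $2np$, then at most $(2n)^b/K$ of the $b$-sets have more than $Knp^b$ common neighbours in it. Given its size, which is at most $2np$, the set $N(v)$ is uniformly random. It contains at most $\delta(np)^b/2$ of these $b$-sets in expectation, and replacing one element changes this number by at most $(2np)^{b-1}$. By Azuma's inequality, \ref{N3} fails at $v$ with probability $e^{-\Omega(np)}$.

We prove~\ref{N4} with $5\delta$ in place of $\delta$. Let $K'$ be large and $u=\lceil K'/p^2\rceil$. If $u>n/2$, the claim is trivial for $K=4K'$. Otherwise it suffices to show, for a fixed $u$-set $U$, that with probability at least $1-n^{-2u}$ either~\ref{N1} fails or
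\begin{equation}\label{eq:avg}
\frac1u\sum_{v\in U}h_P(N(v))\le p^bh_P(V)+5\delta(np)^b
\quad\text{for all $h$ vanishing on $U$}.
\end{equation}
Put $t=\lceil4/p\rceil$. For a $t$-set $T\subseteq V\setminus U$ let $Y_v(T,h)=h_P(N(v)\cap T)$. Averaged over $T$, this equals $\theta h_P(N(v))$ and its expectation equals $\theta p^bh_P(V)$, where $\theta=\binom tb/\binom{n-u}b\ge(np)^{-b}$.

Let $Y'_v$ equal $Y_v$ if $|N(v)\cap T|\le B$, and $0$ otherwise. The size of $N(v)\cap T$ has bounded fifth moment, both for random $T$ under~\ref{N1} and for random $\Gamma$. So for a large constant $B$, passing to $Y'_v$ changes each of the two averages by at most $\delta$.

Call $T$ \emph{bad} if $\frac1u\sum_{v\in U}(Y'_v-\Exp Y'_v)>\delta$ for some $h$. This expression is multilinear in the at most $t^2$ values of $h$ on $T^2$, so only $2^{t^2}$ functions need to be considered. By Hoeffding's inequality, $T$ is bad with probability at most $2^{t^2}e^{-2\delta'u}\le e^{-\delta'u}$, where $\delta'=\delta^2/(4B^8)$.

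Let $\rho$ be the proportion of bad sets, and let $g=\lfloor(n-u)/t\rfloor\ge np/12$. Then $\rho$ is the average, over all families of $g$ disjoint $t$-sets, of the proportion of bad members. Disjoint sets are bad independently, so Jensen's inequality gives $\Exp e^{\delta'ug\rho}\le2^g$. Hence $\rho\le\delta/B^4$ with probability at least $1-n^{-2u}$. In that case the bad sets contribute at most $2\delta$ to the average over $T$, and~\eqref{eq:avg} follows.
\end{proof}

The spanning result needs one more property. A \emph{pattern} is a bipartite graph $J$ with classes $P$ and $Z$, where $|P|\le\Delta$ and $|Z|\le\Delta^2$. Given a $u$-set $U\subseteq V$, a \emph{copy} of $J$ is an embedding that maps $P$ to $U$ and $Z$ to $V\setminus U$. Put $N_J:=u^{|P|}n^{|Z|}p^{e(J)}$. For $B\subseteq V(J)$ let $N_J(B)$ be the minimum of $N_{J'}$ over all induced subgraphs $J'$ of $J$ that contain $B$.

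\begin{lemma}[Pattern lemma]\label{lem:pat}
For all $\Delta$ and $\alpha>0$ there are $c,K>0$ such that the following holds a.a.s.\ if $np\ge\log^2n$ and $\log n\le u\le n/2$. Let $U$ be any $u$-set, and let $J$ be any pattern such that $N_{J'}\ge Kunp$ for all $J'\subseteq J$ with at least two edges.
\begin{enumerate}[label={\rm(\roman*)}]
\item Every subgraph of $\Gamma[U,V\setminus U]$ with at least $\alpha unp$ edges contains at least $cN_J$ copies of $J$.
\item One can delete at most $unp/12$ edges from $\Gamma[U,V\setminus U]$, independently of $J$, so that at most $2N_J$ copies remain and, for each $B\subseteq Z$, at most $KN_J^2/N_J(B)$ pairs of them agree on $B$.
\end{enumerate}
\end{lemma}

Part (i) is a counting result of the kind obtained in~\cite{CG,Sch}. We prove the lemma in Section~\ref{sec:cont}.

\section{Proof of Theorems~\ref{thm:bip}(b) and~\ref{thm:main}}\label{sec:proof}

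We prove both results together and call the first the \emph{spanning case}. There $k=2$ and $np^\lambda\ge C$. So~\eqref{eq:slack} holds with $\eps=1/(\Delta+1)$, and $\ell(H)=1/p$ by Proposition~\ref{prop}. In both cases $\ell:=\ell(H)\le n/C$. We may assume that $k\le\Delta+1$, $\gamma<1/k$ and $\eps<1$.

\subsection{Constants}
Let $d$ be given by Lemma~\ref{lem:D} for $\gamma/4$. The proofs of Claims~\ref{cl:shallow} and~\ref{cl:deep} determine a constant $\zeta>0$ that depends only on $k,\Delta,\gamma,d$. Let $\eps_{\rm BL}$ and $\kappa$ be given by Lemma~\ref{lem:BL} for $\min\{d,\zeta\}/4$, and put
\[
\eta:=\frac1{8\kappa},\qquad
\Lambda:=\Big\lceil\frac{10\Delta^2}{\eps}\Big\rceil,\qquad
\eps_1:=\frac{\eps}{2\Delta^3\Lambda},\qquad
L:=\Big\lceil\frac{24}{\eps_1}\Big\rceil.
\]
Choose $\eps'$ small, and let $r_1$ be given by Lemma~\ref{lem:D} for $\eps'$. Then choose $\xi$ and $\delta$, each sufficiently small in terms of all earlier constants. Let $\beta$ satisfy Lemma~\ref{lem:H} for $\xi$ and all $r\le r_1$. Let $\sigma$ be given by Lemma~\ref{lem:union} for $\delta^2$, and put
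\[
M:=\lceil5/\sigma\rceil,\qquad p':=p/M,\qquad q:=\sigma\delta^2p/K_L,\qquad N:=\tbinom n2.
\]
Finally let $C$ be large. In this section $K$ denotes a constant that may change from line to line and may depend on all constants except $C$.

\subsection{The dense model}
Colour the edges of $\Gamma$ randomly with $M$ colours. Each colour class $\Gamma_i$ is distributed as $G_{n,p'}$, and a.a.s.\ satisfies Lemma~\ref{lem:nbhd} with $\delta$. In the spanning case it a.a.s.\ also satisfies Lemma~\ref{lem:pat} with $u:=np'/(10M)$ and $\alpha:=c_0/4$, where $c_0:=\frac12(\gamma/8)^{k+1}$.

For every $n$-vertex graph $H$ with $\Delta(H)\le\Delta$ and every graph $G_0$ on $V$, apply Lemma~\ref{lem:cont} with $L$, $\delta^2$ and $q$ to the down-set of all graphs $I$ on $V$ with $H\not\subseteq I\cup G_0$. For $S\subseteq V$, apply Lemma~\ref{lem:union} to the pairs in $E_T$ that meet $S$, and again to those inside $S$. There are $n^{O(n)}$ choices for $H$ and $S$, so a.a.s.
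\begin{equation}\label{eq:deg}
\sum_{v\in S}\deg_{\Gamma\cap E_T}(v)\le p\sum_{v\in S}\deg_{E_T}(v)+\delta^2pn^2
\end{equation}
for all $H$ and $S$ and all $G_0,T\subseteq\Gamma$ with at most $\sigma pN$ edges each. We fix an outcome with all these properties.

Let $G$ and $H$ be as in the theorem, and suppose that $H\not\subseteq G$. Add isolated vertices to $H$ until it has $n$ vertices. Declare $\delta n$ of the new vertices \emph{spare}, or all of them if there are fewer.

For each $v$ choose a colour $i(v)$ such that $G$ contains at least a $(1-\frac1k+\gamma)$-proportion of the $\Gamma_{i(v)}$-edges at $v$. Let $N_0(v)$ be the neighbourhood of $v$ in $G\cap\Gamma_{i(v)}$, and let $G_0$ consist of all edges $vw$ with $w\in N_0(v)$. Then $e(G_0)\le\sigma pN$. In the spanning case fix a set $V^*$ such that every $N_0(v)$ has at least $np'/5$ vertices both inside and outside $V^*$; a random set has this property. Otherwise put $V^*=\emptyset$.

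The graph $G$ belongs to the down-set of $H$ and $G_0$. Let $T$ be assigned to it. Let $S_0$ be the set of vertices of degree less than $(1-\frac1k+\frac\gamma2)n$ in $E'_T$. Since $G\subseteq\Gamma\cap E_T$, inequality~\eqref{eq:deg} gives $(\gamma/2-o(1))|S_0|np\le2\delta^2pn^2$. So $|S_0|\le\delta n$. Let $D$ be the graph induced by $E'_T$ on $V':=V\setminus S_0$. Then $\delta(D)\ge(1-\frac1k+\frac\gamma4)|V'|$.

We regard the members of $\cF_T$ as graphs without isolated vertices, and call those that are isomorphic to subgraphs of $H$ \emph{conflicts}. By~\ref{C2} it suffices to find an embedding of $H$ with the following property:
\begin{equation}\label{eq:goal}
\parbox{0.8\linewidth}{some edges of $H$ are mapped into $G_0$, and the others are mapped onto a subgraph of $D$ that contains no conflict.}
\end{equation}

Apply Lemma~\ref{lem:D} to $D$. Then apply Lemma~\ref{lem:H}, with $s_a$ the proportion of $V'$ that lies in block $a$, to obtain $f$. For each block choose greedily $3\delta n$ non-spare vertices of $H$ whose balls of radius $3$ are mapped into that block. We call them its \emph{centres}. As $\delta$ is small, we can arrange that any two centres are at distance more than $3\Lambda$.

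\subsection{Gadgets}
A \emph{shallow gadget} at a centre $x$ is an injection $g$ from the ball of radius $1$ about $x$ into $V$. Its \emph{real} edges are the edges at $x$. A \emph{deep gadget}, used only in the spanning case, is an injection from the ball of radius $2$, and all edges of this ball are real. The vertex $g(x)$ is the \emph{root}. The image of the vertices at distance exactly $1$, respectively $2$, from $x$ is the \emph{rim}. We require that
\begin{itemize}
\item real edges are mapped to $G_0$, the other edges of the ball to $D$, and the rim lies in $V'$;
\item for each $y$ outside the ball, the images of its neighbours in the ball have at least $\zeta|V_{f(y)}|$ common $D$-neighbours in $V_{f(y)}$.
\end{itemize}

\begin{claim}\label{cl:rich}
For every bipartite graph $I$ between a set $U$ and $V'\setminus U$ there is a block with the following property. Let $J$ be a pattern with no isolated vertex in $Z$. Suppose that $I$ contains at most $\nu$ copies of $J$, and that each subgraph with at least $c_0e(I)$ edges contains at least $c_1\nu$. Then, for at least $c_0c_1\nu/2$ copies, the image of $Z$ has at least $c_0c_1|V_i|/2$ common $D$-neighbours in every cluster $V_i$ of the block.
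\end{claim}

\begin{proof}
Choose block $a$ with probability $s_a$, and a random vertex $z_j$ in each of its $k$ clusters. Let $w\in V'$. By the minimum degree of $D$, with probability at least $\gamma/8$ the vertex $w$ is adjacent to at least a $\gamma/8$-proportion of every cluster of the block. So $w$ is adjacent to all $z_j$ with probability at least $2c_0$.

Hence there is a block for which, with probability at least $c_0$, at least $c_0e(I)$ edges of $I$ end in the common neighbourhood of the $z_j$. For each copy of $J$ consider the probability that all $z_j$ are adjacent to the whole image of $Z$. These probabilities sum to at least $c_0c_1\nu$, so at least $c_0c_1\nu/2$ of them are at least $c_0c_1/2$.
\end{proof}

Call $B\subseteq N_0(v)$ \emph{light for $v$} if its number of common neighbours in $\Gamma_{i(v)}$ obeys the bound in~\ref{N3}. A given set $B$ is light for at most $K(1+np^{|B|})$ vertices $v$.

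\begin{claim}\label{cl:shallow}
Let $Y\supseteq S_0$ satisfy $|Y|\le\xi n$. For all but $K\ell$ vertices $v\in S_0$ there is a block such that each of its centres has a random shallow gadget with root $v$ and the following properties. The rim avoids $Y\cup V^*$. It contains a given non-empty set $B$ with probability at most $K(np)^{-|B|}$, and never does so unless $B$ is light for $v$.
\end{claim}

\begin{proof}
For a centre $x$ of degree $b$ we find $c(np')^b$ gadgets with rim in $W:=N_0(v)\setminus(Y\cup V^*)$, where $c>0$ does not depend on $\delta$. By~\ref{N3}, at least half of them have only light subsets in their rim, and we take one of these uniformly at random. By~\ref{N2} we may assume that $v$ has at most $2\xi np'$ neighbours in $Y$ in the graph $\Gamma_{i(v)}$.

If $H$ is triangle-free, note that $|W|\ge np'/10$. Apply Claim~\ref{cl:rich} with $U=\{v\}$, with the star from $v$ to $W$ as $I$, and with the star at $x$ as $J$. We can take $\nu=|W|^b$ and $c_1=c_0^\Delta/2$.

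Suppose that $H$ contains a triangle, so that $\ell\ge p^{-2}$ and $V^*=\emptyset$. Let $U_i$ be the set of $\Gamma_{i(v)}$-neighbours of $v$ in $V_i$. By~\ref{N2} we may assume that $|U_i|=p'|V_i|\pm\delta np'$ for all $i$. Since $|W|\ge(1-\frac1k+\frac{3\gamma}4)np'$, there is a block in which every cluster satisfies $|W\cap V_i|\ge\gamma|U_i|/5$.

For $ij\in E(R')$ let $h$ be the indicator function of $D$ minus the density of $(V_i,V_j)$ on $V_i\times V_j$, and zero elsewhere. The average of $h(y,z)h(y',z)h(y,z')h(y',z')$ over $y,y'\in V_i$ and $z,z'\in V_j$ is at most $4\eps'$. Apply~\ref{N4} to $h$ with this $4$-cycle. Apply it also, with a single arc, to the function
\[
(y,y')\mapsto\Big(\frac1{|V_j|}\sum_zh(y,z)h(y',z)\Big)^2.
\]
For all but $Kp^{-2}$ vertices $v\in S_0$, the corresponding averages over $(U_i,U_j)$ and over $(U_i,V_j)$ are then at most $5\eps'$. By the Cauchy--Schwarz inequality, $h$ has normalised cut norm at most $(5\eps')^{1/4}$ on both pairs.

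Map each neighbour $y$ of $x$ at random to $W\cap V_{f(y)}$, and each second neighbour $z$ at random to $V_{f(z)}$. By the counting lemma, with probability at least $d^{\Delta^2}/2$ all edges of $H-x$ that meet $N(x)$ go to $D$. So at least a $d^{\Delta^2}/5$-proportion of the choices for $N(x)$ are gadgets, provided that $\zeta\le d^{\Delta^2}/4$.
\end{proof}

\begin{claim}\label{cl:deep}
In the spanning case let $v\in V$, let $Y\supseteq S_0\cup\{v\}$ satisfy $|Y|\le\xi n$, and let $|Y^*|\le np'/10$. There is a block such that each of its centres $x$ has a random deep gadget $g$ with root $v$ and the following properties. The set $g(N(x))$ lies in $V^*\setminus Y^*$, and the rim avoids $Y$. For every set $B$ of second neighbours of $x$ there is a subgraph $F_B$ of the ball, containing $x$ and $B$, such that $g$ agrees with any given map on $B$ with probability at most $Kn^{1-v(F_B)}p^{-e(F_B)}$.
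\end{claim}

\begin{proof}
Choose a set $U$ of $u$ vertices $w\in N_0(v)\cap V^*\setminus Y^*$ that all have the same colour $i(w)=i$. Let $I$ consist of the edges $wy$ with $w\in U$ and $y\in N_0(w)\setminus(Y\cup U)$. As $np^2\ge C$, property~\ref{N2} gives $e(I)\ge unp'/3$. Remove from $I$ the edges specified by Lemma~\ref{lem:pat}(ii) for $\Gamma_i$. At least $unp'/4$ edges remain, and we take the block that Claim~\ref{cl:rich} gives for them.

Let $J$ be the pattern between the first and second neighbours of $x$. For $J'\subseteq J$ let $F$ be obtained by adding $x$ and its edges to $J'$. Then $N_{J'}\ge n^{v(F)-1}p^{e(F)}/K$. If $e(J')\ge2$, this is at least $Cn^2p^2/K$ by Proposition~\ref{prop}. So Lemma~\ref{lem:pat} applies to $J$, and Claim~\ref{cl:rich} with $\nu=2N_J$ yields $N_J/K$ gadgets. The resulting bound on $\zeta$ depends only on $\Delta$ and $\gamma$.

Discard a gadget if, for some $B$, more than $K'N_J/N_J(B)$ copies agree with it on $B$. By Lemma~\ref{lem:pat}(ii), at least half of the gadgets survive if the constant $K'$ is large. Take one of these uniformly at random.
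\end{proof}

\subsection{Weights}
Put $m:=n/(4kr)$ and $\omega:=\kappa/m$. Let $A$ be a component of a conflict. Call it \emph{short} if $v(A)\le\Lambda$, and \emph{long} otherwise. At most $(2\Delta)^{v(A)}$ embeddings of $A$ into $H$ contain a given vertex.

No vertex of $H$ is within distance $\Lambda$ of the balls of two centres. So a short component can meet only one ball. A long component has at least $\Lambda$ vertices within distance $\Lambda$ of each ball that it meets, and hence has at most $\eps v(A)/4$ vertices in the balls. Accordingly we put
\[
\mu_0(A):=\begin{cases}n(2\Delta\omega)^{v(A)}&\text{if $A$ is short},\\
n^{1+\eps v(A)/4}(2\Delta\omega)^{v(A)}&\text{if $A$ is long}.\end{cases}
\]

An embedding $\iota\colon A\to H$ is \emph{attached} to a gadget $g$ if it meets the ball of $g$, uses no real edge of $g$, and $\iota^{-1}$ agrees with $g$ wherever both are defined. For short $A$ let $\mu_g(A)$ be the sum of $\omega^{t(\iota)}$ over all attached embeddings, where $t(\iota)$ is the number of vertices placed outside the ball. For long $A$ put $\mu_g(A):=0$.

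For a conflict with components $A_1,A_2,\dots$ expand the product
\[
\prod_i\Big(\mu_0(A_i)+\sum_g\mu_g(A_i)\Big),
\]
where $g$ runs over all gadgets chosen so far, including those that we later discard. Each \emph{term} of the expansion assigns to every component either $0$ or a gadget. The \emph{load} of a gadget is the sum of all terms that use it. The \emph{load} of $w\in V$ is the sum of all terms whose conflict contains $w$, and $w$ is \emph{heavy} if its load exceeds $1/\kappa$. Let $\Phi$ be the sum of all terms, each multiplied by the number of vertices of its conflict. The loads of the vertices sum to $\Phi$, and the loads of the gadgets sum to at most $\Phi$.

\subsection{Covering vertices of low degree}
While more than $K\ell$ vertices of $S_0$ are uncovered, apply Claim~\ref{cl:shallow} with $Y$ consisting of $S_0$ and all vertices used so far. Cover one more vertex of $S_0$ by a random shallow gadget at a fresh centre. Let $\Phi_1$ be the final value of $\Phi$.

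\begin{claim}\label{cl:first}
$\Exp\Phi_1\le K\ell$.
\end{claim}

\begin{proof}
Let $A$ be a short component with $j$ edges. For non-empty $B\subseteq V(A)$ let $A_B$ be obtained by joining a new vertex to $B$. Then $\mu_g(A)\le K\sum_Bn^{|B|-v(A)}$, where $B$ runs over the non-empty subsets of $V(A)$ that lie in the rim of $g$ and for which $A_B$ is isomorphic to a subgraph of $H$.

The bound of Claim~\ref{cl:shallow} holds conditionally on the past, and each root is treated once. So for any roots and any disjoint sets $B$ prescribed for them, the probability that every set lies in the rim of its root is at most $\prod_BK(np)^{-|B|}$. This remains true if several sets belong to the same root. It follows that the expected product for a conflict is at most $\prod_i\bar\mu(A_i)$, where $\bar\mu=\mu_0$ for long components and, for short ones,
\[
\bar\mu(A):=\mu_0(A)+K\sum_B(1+np^{|B|})(np)^{-|B|}n^{|B|-v(A)}
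\le Kp^j\,\frac{\ell_A+\ell}{n^2p}.
\]
Here $B$ runs over all sets for which $A_B$ is isomorphic to a subgraph of $H$. The inequality holds because $n^{1-v(A)}=p^j\ell_A/(n^2p)$ and $n^{-v(A)}p^{-|B|}=p^j\ell_{A_B}/(n^2p)$.

We have $\ell_A=n$ if $j=1$, and $\ell_A\le\ell\le n$ otherwise. For long $A$ with $j$ edges, \eqref{eq:slack} gives $\bar\mu(A)\le p^jn^{-\eps v(A)/2}$. So every component with $j$ edges satisfies
\begin{equation}\label{eq:comp}
\frac{\bar\mu(A)}{p^j}\le\min\Big\{\frac K{np},\,n^{-\eps_1j}\Big\},
\qquad\text{and}\qquad
\frac{\bar\mu(A)}{p^j}\le\frac{K\ell}{n^2p}\quad\text{if }j\ge2.
\end{equation}

By~\ref{C3} there are at most $Kn^2p^{1-j}$ conflicts with $j\le L$ edges. The connected ones contribute at most $K\ell$ to $\Exp\Phi_1$, and the others at most $Kn^2p/(np)^2\le K\ell$. The conflicts with more than $L$ edges contribute at most $\sum_{j>L}2j(Kn^{12/L-\eps_1})^j=o(1)$.
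\end{proof}

With probability at least $2/3$ we thus have $\Phi_1\le K\ell$, and we continue only in this case. Discard all gadgets of load more than $\eta$. Now at most $K\ell$ vertices of $S_0$ are uncovered, and at most $K\ell$ vertices are heavy. Outside the spanning case we leave the uncovered ones among all these vertices unused. We assign spare vertices to them, which is possible as $K\ell\le\min\{C\ell,\delta n\}$, and proceed to Section~\ref{sec:finish}.

\subsection{The spanning case}
While some uncovered vertex $v$ is heavy or lies in $S_0$, cover it by a deep gadget at a fresh centre. We use Claim~\ref{cl:deep}, where $Y$ consists of $S_0$, $v$ and all vertices used so far, and $Y^*$ consists of the vertices used by deep gadgets. We stop after at most $t_0=K/p$ steps, with $t_0$ specified below, so the claim always applies.

The new gadget can meet an earlier gadget only in the root of a shallow one, because the rims of shallow gadgets avoid $V^*$. If it does, we discard the shallow gadget. Its root remains covered.

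Let $A_1,\dots,A_t$ be components of one conflict, with $j$ edges in total. We bound the conditional expectation of $\prod_i\mu_g(A_i)$ for the new gadget $g$ at $x$. The product vanishes unless all $A_i$ are short and $t\le\Delta^2$. There are at most $K$ ways to embed the $A_i$ so that each meets the ball, uses no real edge, and no two share a vertex of the ball. Fix one, and let $B$ be the set of vertices of the ball that it uses. Glue $F_B$ to the disjoint union of the $A_i$ along $B$, and call the result $F$. This choice contributes at most $Kp^jn^{1-v(F)}p^{-e(F)}$.

The graph $F$ is bipartite and $\Delta(F)\le\Delta$. Each $A_i$ has a vertex $z_i$ placed at distance $3$ from $x$. It lies in the class opposite to $x$ and is not adjacent to $x$. So Proposition~\ref{prop} gives $n^{v(F)-1}p^{e(F)}\ge Cn^2p$, unless $v(F)=3$. In that case $j=1$ and the left-hand side equals $n^2p$.

Moreover, $n^{v(F)}p^{e(F)}=\prod_ynp^{\deg_F(y)/2}$, and each factor is at least $np^{\Delta/2}\ge p^{-1/2}\ge1$. So the factors of any closed neighbourhood multiply to at least $n$. The closed neighbourhoods of $x,z_1,\dots,z_t$ are disjoint, whence $n^{v(F)}p^{e(F)}\ge n^{t+1}$. Altogether
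\begin{equation}\label{eq:group}
p^{-j}\,\Exp\prod_i\mu_g(A_i)\le K\min\Big\{\frac1{n^2p},\,n^{-t}\Big\},
\quad\text{and this is at most }\frac K{Cn^2p}\text{ if }j\ge2.
\end{equation}

Call a term \emph{pure} if it assigns all components to one deep gadget, and \emph{mixed} if it uses a deep gadget and is not pure. Pure terms have at most $\Delta^3\Lambda\le L$ edges. By~\ref{C3} and~\eqref{eq:group}, the pure terms of $g$ contribute at most $K/C\le\eta/2$ to $\Phi$ in expectation. We choose $g$ conditioned on this contribution being at most $\eta$. This at most doubles the bounds in~\eqref{eq:group}.

In a mixed term, call the set of components assigned to one deep gadget a \emph{group}. We measure contributions relative to $p$ per edge. Summed over the $t_0$ steps, a group contributes a factor at most $K/(n^2p^2)\le K/(np)$. By~\eqref{eq:comp}, a component outside the groups contributes at most $K/(np)$. A mixed term has a group and at least one further factor. So mixed terms with at most $L$ edges contribute to $\Exp\Phi$ at most
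\[
Kn^2p\cdot\frac1{n^2p^2}\cdot\frac1{np}\le\frac KC.
\]

For a conflict with $j>L$ edges, there are at most $K^j$ ways to choose which components lie in groups, the first component of each group, and the group sizes. A group of size $t$ can then be completed in at most $n^{t-1}$ ways. By~\eqref{eq:group} it contributes in total a factor at most $n^{t-1}t_0Kn^{-t}\le K/(np)\le n^{-\eps_1j'}$, where $j'\le\Delta^3\Lambda$ is its number of edges. Together with~\eqref{eq:comp} and~\ref{C3}, this shows that these conflicts contribute $o(1)$.

Hence with positive probability we have both $\Phi_1\le K/p$ and a total contribution of at most $\eta$ from mixed terms. Fix such an outcome. After $t$ steps at most $\kappa(\Phi_1+\eta t+\eta)\le K/p+t/8$ vertices are heavy. Each step permanently covers a heavy vertex or one of the at most $K/p$ vertices of $S_0$ that were left over. So if a further step is needed, then $t+1\le K_0/p+t/8$, for a constant $K_0$ that does not depend on $t_0$. With $t_0:=\lceil2K_0/p\rceil$, the process therefore ends with all heavy vertices and all of $S_0$ covered.

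\subsection{Completing the embedding}\label{sec:finish}
In both cases the gadgets that we have kept are disjoint and have load at most $2\eta$, and $\Phi\le K\ell\le\eta n$. Let $H'$ be the part of $H$ that is not yet embedded. The $v(H')$ remaining vertices of $V$ lie in $V'$ and are not heavy. For each $i$, the numbers of remaining vertices in $V_i$ and in $f^{-1}(i)$ differ by at most $3\xi n$.

We first adjust the clusters. Write $i\to i'$ if $i$ is adjacent in $R$ to the $k-1$ other vertices of the block of $i'$. Then a typical vertex of $V_i$ can be moved to $V_{i'}$ without destroying super-regularity. By~\ref{D1} we have $(a,j)\to(a\pm1,j)$, and every vertex of $R$ is adjacent to a whole block. So this digraph is strongly connected. Moving vertices along its paths, we make the sizes match while changing each cluster by $O(kr\xi n)$ vertices. The new partition is $(\eps_{\rm BL},d/4)$-regular on $R$ and $(\eps_{\rm BL},d/4)$-super-regular on $R'$.

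Let $I_y$ consist of the vertices of $V_{f(y)}$ that are adjacent in $D$ to the images of all embedded neighbours of $y$. Then $|I_y|\ge\zeta|V_{f(y)}|/2$, and all but $2\xi n\le\eps_{\rm BL}m$ vertices of $H'$ are ordinary.

Consider an embedding $\iota$ of a conflict into $H$ that uses no real edge of a kept gadget and whose inverse agrees with the kept gadgets. The restriction of $\iota^{-1}$ to $H'$ is not empty. Otherwise all components would be short and attached to gadgets, and some kept gadget would have load at least $1$. Let $\cA$ consist of those restrictions whose image lies among the remaining vertices.

We check~\eqref{eq:local}. At a vertex of $V$ the sum is at most its load, which is at most $1/\kappa$. At $y\in V(H')$, consider the component placed over $y$. If it is long or meets no kept gadget, then its embeddings through $y$ have total weight at most $\mu_0/n$, so these cases contribute at most $\Phi/n$. Otherwise it is attached to the unique gadget within distance $\Lambda$ of $y$, and these cases contribute at most $2\eta$. The total is at most $3\eta\le1/\kappa$.

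Lemma~\ref{lem:BL} now embeds $H'$, and the resulting embedding of $H$ satisfies~\eqref{eq:goal}. This contradiction completes the proof.\qed

\section{Containers}\label{sec:cont}

Given a down-set $\cJ$, we say that $W\in\cJ$ \emph{blocks} a set $S$ if $W\cup S\notin\cJ$. The following lemma is a variant of~\cite[Theorem~E]{CS}.

\begin{lemma}\label{lem:stable}
Let $\cI$ be a down-set on an $N$-set and let $t,\delta>0$. To each $I\in\cI$ one can assign $T\subseteq I$ with $|T|\le t/\delta$, and to $T$ a down-set $\cJ\subseteq\cI$ containing $I$, such that every $W\in\cJ$ with $|W|\le t$ blocks at most $\delta N$ elements of $E_T:=\bigcup\cJ$.
\end{lemma}

\begin{proof}
Start with $\cJ=\cI$ and $T=\emptyset$. While some $W$ violates the conclusion, take the first such $W$ in a fixed order. If $W\subseteq I$, add $W$ to $T$ and replace $\cJ$ by $\{S\colon S\cup W\in\cJ\}$. Otherwise remove all supersets of $W$ from $\cJ$.

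Each step shrinks $\cJ$ and keeps $I$ in it. A step of the first kind removes more than $\delta N$ elements from $\bigcup\cJ$, so there are at most $1/\delta$ of these. The final $T$ determines the whole process, since $W\subseteq I$ holds in a step exactly when $W\subseteq T$.
\end{proof}

The next proof follows the scheme of Campos and Cheng~\cite{CC}, who sample in rounds from the hard-core measure and count by switching. We spend almost all of the randomness on the last few rounds, which is what avoids the logarithmic loss for small sets.

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
Apply Lemma~\ref{lem:stable} with $t=K_LqN$, and put $\sigma=1/(2L)$. We construct an increasing sequence of members of $\cJ$, starting with $W_0=\emptyset$ and $s=N$. While $s\ge2$ we perform the following round.

Put $s'=s-\lceil\sigma s\rceil$ and $\theta=qs^{-\sigma}$. Let $\mathcal B$ be the family of sets of size at most $s$ that are blocked by $W_0$. Choose $W\in\cJ$ containing $W_0$ with probability proportional to $\theta^{|W|}$. As $\cJ$ is a down-set, $\Exp|W\setminus W_0|\le\theta N$. Call $S\in\mathcal B$ \emph{stuck} if $W$ blocks no subset of $S$ of size at most $s'$. In that case $|S|>s'$. We claim that the expected number of stuck sets is at most
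\begin{equation}\label{eq:stuck}
4^s(N+1)^{2(s-s')-1}\theta^{-s'}.
\end{equation}

For stuck $S$ let $B$ consist of its first $s'$ elements. Then $W':=W\cup B$ lies in $\cJ$, and is at least $\theta^{s'}$ times as likely as $W$. We count the pairs $(W,S)$ that lead to a given $W'$. There are at most $(N+1)^{s-s'}$ choices for $S\setminus B$, and this determines $W\cup S$. Let $S'$ be the first member of $\mathcal B$ inside $W\cup S$. Then $W$ blocks $S\cap S'$, so $|S\setminus S'|\le s-s'-1$. This leaves at most $2^s(N+1)^{s-s'-1}$ choices for $S$, and then at most $2^s$ for $W$. This proves~\eqref{eq:stuck}.

Fix $W$ for which both $|W\setminus W_0|$ and the number of stuck sets are at most three times their bounds. Add the stuck sets to $\cF_T$, and continue with $W_0=W$ and $s=s'$.

Since $s$ decreases geometrically, the final $W$ has size at most $3qN\sum s^{-\sigma}\le K_LqN$. So it blocks at most $\delta N$ elements of $E_T$, and we remove these to obtain $E'_T$. A set outside $\cI$ is blocked by $\emptyset$. By induction over the rounds, it contains a stuck set or an element blocked by the final $W$. This gives~\ref{C2}.

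Each size $j$ occurs in only one round, namely the one with $s'<j\le s$. If $s\le2L$, then $j=s=s'+1$, and three times~\eqref{eq:stuck} is at most $K_LNq^{1-j}$. This gives both bounds in~\ref{C3} for these sizes. If $s>2L$, then $s-s'\le2\sigma s$ and $j>s/2>L$, and three times~\eqref{eq:stuck} is at most $N^{6\sigma s}q^{-j}\le(N^{6/L}/q)^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pat}]
Fix $U$ and $J$. All failure probabilities below are $e^{-\Omega(unp)}$, which allows a union bound over $U$. Let $E$ be the set of pairs between $U$ and $V\setminus U$. The expected number of pairs of copies that overlap in the vertex set $Y$ of the first copy is $O(N_J^2/N_{J[Y]})$. Here and below, implied constants depend only on $\Delta$.

For (ii) we use the deletion method of R\"odl and Ruci\'nski~\cite{RR}. Consider a family of edge sets of size at most $s$, with repetitions allowed, of which $\mu$ are present in expectation. Suppose that more than $2\mu$ remain after any deletion of at most $ts$ edges. Then at least $(2\mu)^t$ sequences of $t$ disjoint members are present, which has probability at most $2^{-t}$. Apply this with $t=\Omega(unp)$ to the copies of each pattern, and for each $B$ to the pairs of copies that agree on $B$.

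For (i), note that by convexity any $\alpha un/2$ pairs of $E$ span at least $2c_1u^{|P|}n^{|Z|}$ copies of $J$, for some $c_1=c_1(\Delta,\alpha)>0$. Let $\delta$ be small in terms of $c_1$, let $\sigma$ be given by Lemma~\ref{lem:union} for $\alpha/2$, and put $q=\sigma\delta p/2$. Write $N'_J$ for $N_J$ with $q$ in place of $p$. For large $K$, every subgraph $J'$ of $J$ with an edge satisfies $N'_{J'}\ge qun$.

Let $\cI$ be the down-set of subsets of $E$ with fewer than $c_1N'_J$ copies of $J$. Apply Lemma~\ref{lem:stable} with $t=2q|E|$. Suppose that a subgraph of $\Gamma[U,V\setminus U]$ with at least $\alpha unp$ edges lies in $\cI$. By Lemma~\ref{lem:union} its container has $|E_T|\ge\alpha un/2$.

Let $X$ be a new $q$-random subset of $E$. In expectation $X\cap E_T$ contains at least $2c_1N'_J$ copies. Go through the first $t$ elements of $X$ in random order, and add each to an initially empty set $W$ if $W$ stays in $\cJ$. Call the other elements of $X\cap E_T$ \emph{rejected}. Each step rejects an element with probability at most $2\delta$, so at most $5\delta q|E|$ elements are rejected in expectation.

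Let $\deg(e)$ be the number of copies in $X$ that contain $e$. Then $\Exp\sum_e\deg(e)^2=O((N'_J)^2/(qun))$. By the Cauchy--Schwarz inequality, the expected number of copies with a rejected edge is $O(\sqrt\delta N'_J)$. So some $W\in\cJ$ contains at least $c_1N'_J$ copies, which contradicts $\cJ\subseteq\cI$. Since $q/p$ depends only on $\Delta$ and $\alpha$, this proves (i).
\end{proof}

\section{A partition of $H$}\label{sec:H}

\begin{proof}[Proof of Lemma~\ref{lem:H}]
We first recall a standard connecting argument. Let $Q\ne Q'$ be ordered $k$-cliques of $R$. Each of their $2k$ entries is non-adjacent to fewer than $r$ vertices, itself included. So some vertex $z$ is non-adjacent to at most one entry. Entries on which $Q$ and $Q'$ agree are counted twice. Hence we can put $z$ into a coordinate in which they differ, and both remain cliques. Repeating this, we join $Q$ to $Q'$ by at most $2k$ steps, each changing at most one coordinate.

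Fix a proper $k$-colouring $\chi$ of $H$, and cut the bandwidth ordering into $t$ intervals of almost equal length. For each interval independently, choose block $a$ with probability $s_a$ and a uniformly random ordering $Q$ of it, and map each vertex $x$ of the interval to $Q(\chi(x))$. The number of vertices mapped to $(a,j)$ has mean $s_an/k$ and variance at most $4n^2/t$. For large $t$, Chebyshev's inequality gives an outcome in which all these numbers are within $\xi n/2$ of their means.

Now cut $2k$ segments of length $\lceil\beta n\rceil$ from the start of each interval after the first. On these use the cliques that join the previous ordered block to the present one. Edges only join equal or consecutive segments, so the result is a homomorphism. At most $t(2k+2)\lceil\beta n\rceil\le\xi n/2$ vertices are changed, or have a neighbour that is changed or lies in another interval.
\end{proof}

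\section{The conflict-free blow-up lemma}

The proof compares the numbers of partially correct embeddings, in the spirit of Rosenfeld's counting method~\cite{Ro} and its use in~\cite{CDMM}. Excusing vertices of both graphs lets us bound probabilities by swapping, as in the local lemma for injections~\cite{LS}.

\begin{proof}[Proof of Lemma~\ref{lem:BL}]
Put $d_1=(d/2)^{\Delta+1}$, $c=\frac1{12}d_1^{\Delta+1}d^{\Delta^2}(d^{2\Delta}/40)^{\Delta+1}$ and $K=e/c^2$. Let $\eps$ be small and $\kappa\ge K$ large. Implied constants depend only on $\Delta$ and $d$.

An \emph{arrangement} is a bijection $\pi\colon V(H)\to V(D)$ with $\pi(x)\in V_{f(x)}$ for all $x$. A \emph{defect} of $\pi$ is a subset of $\pi$ of one of three kinds: a pair $(x,u)$ with $u\notin I_x$, two pairs that map an edge to a non-edge, or a member of $\cA$. For $O\subseteq V(H)\cup V(D)$ let $\Omega(O)$ be the set of arrangements in which every defect involves an element of $O$.

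Choose $O$ to maximise $c^{|O|}|\Omega(O)|$, and put $Z=|\Omega(O)|>0$. It suffices to show that $O=\emptyset$. Suppose that $o\in O$. We show that $|\Omega(O\setminus\{o\})|>cZ$, which contradicts maximality.

\smallskip\noindent\emph{Spreading.}
For every $Y\subseteq V(H)$ and every partial map $\alpha$ we have
\begin{equation}\label{eq:spread}
|\{\pi\in\Omega(O\cup Y)\colon\alpha\subseteq\pi\}|\le c^{-|Y|}(K/m)^{|\alpha|}Z.
\end{equation}
Indeed, there are at least $(m/e)^{|\alpha|}$ injections $\alpha'$ that have the same domain as $\alpha$ and respect the clusters. For each, fix a permutation of $V(D)$ that preserves the clusters, turns $\alpha$ into $\alpha'$, and fixes all vertices outside their images. Composing it with $\pi\supseteq\alpha$ gives an arrangement in which every new pair contains a vertex involved in $\alpha$. Distinct pairs $(\pi,\alpha')$ give distinct arrangements. All of these lie in $\Omega(O')$ for one set $O'\supseteq O$ with $|O'|\le|O|+|Y|+2|\alpha|$. Now maximality gives~\eqref{eq:spread}.

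\smallskip\noindent\emph{Typical arrangements.}
Let $i$ be the index with $o\in f^{-1}(i)\cup V_i$. Fix one of the $|V_i|$ pairs $(x,u)\in f^{-1}(i)\times V_i$ that contain $o$. Given $\pi$, let $C(z)$ be the set of vertices of $I_z$ adjacent to all of $\pi(N(z))$. For ordinary $z$ let $\rho_z\ge d^\Delta$ be the product of the densities of $(V_{f(z)},V_{f(y)})$ over $y\in N(z)$, and let $h_z=1_{C(z)}-\rho_z$ on $V_{f(z)}$.

For ordinary $y_0\in f^{-1}(i)$ and $y\in N(y_0)$, let $S_y$ be the set of neighbours of $u$ in $V_{f(y)}$ that are adjacent to $\pi(z)$ for every neighbour $z$ of $y$ outside $\{y_0\}\cup N(y_0)$. Call $\pi$ with $\pi(x)=u$ \emph{typical} if
\begin{enumerate}[label={\rm(\alph*)}]
\item $|C(x)|\ge d_1|V_i|$;
\item all but $\sqrt\eps m$ ordinary $y_0\in f^{-1}(i)$ satisfy $|S_y|\ge d_1|V_{f(y)}|$ for all $y\in N(y_0)$;
\item for $j=i$ and for each $R'$-neighbour $j$ of $i$, all but $\sqrt\eps m^2$ pairs of ordinary $z,z'\in f^{-1}(j)$ satisfy $|\langle h_z,h_{z'}\rangle|\le8\Delta\eps|V_j|$.
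\end{enumerate}

Ignore the $O(1)$ vertices in (b) that are close to $x$, and the $O(m)$ pairs in (c) that are close to $x$ or to each other. Each remaining inequality depends on the images of at most $2\Delta$ vertices other than $x$. By regularity, and by super-regularity at $u$, it fails for an $O(\eps)$-proportion of these images. So by~\eqref{eq:spread} it fails for $O(\eps Z/m)$ of the $\pi\in\Omega(O)$ with $\pi(x)=u$. By Markov's inequality, at most $Z/(40m)$ of these $\pi$ are not typical.

Let $\pi$ be typical and let $j$ be as in (c). By the Cauchy--Schwarz inequality, for all $P\subseteq f^{-1}(j)$ and $S\subseteq V_j$ there are at least $d^\Delta|P||S|-O(\eps^{1/4}m^2)$ pairs $(z,w)\in P\times S$ with $w\in C(z)$. Hence all but $O(\eps^{1/4}m)$ vertices $w\in V_j$ are \emph{popular}, meaning that they lie in $C(z')$ for at least $d^\Delta m/2$ vertices $z'$. For popular $w$, all but $O(\eps^{1/4}m)$ vertices $z\in f^{-1}(j)$ are \emph{linked} to $w$, meaning that at least $d^{2\Delta}m/4$ vertices $z'$ satisfy $w\in C(z')$ and $\pi(z')\in C(z)$.

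\smallskip\noindent\emph{The move.}
Choose $y_0\in f^{-1}(i)$ uniformly at random, and let $y_1,\dots,y_t$ be its neighbours. For $0\le j\le t$ choose $z_j$ and $z'_j$ uniformly from $f^{-1}(f(y_j))$. Abandon the move if two of $x,y_0,z_0,z'_0,\dots,z_t,z'_t$ are within distance $3$, which has probability $O(1/m)$. Otherwise let $\pi'$ agree with $\pi$ except that
\[
\pi'(x)=\pi(z_0),\quad\pi'(y_0)=u,\quad\pi'(y_j)=\pi(z_j)\ \ (j\ge1),\quad
\pi'(z_j)=\pi(z'_j),\quad\pi'(z'_j)=\pi(y_j)\ \ (j\ge0).
\]
For fixed random choices, $\pi\mapsto\pi'$ is an injection that permutes the images of a set $Y$ of at most $3\Delta+4$ vertices.

If $\pi$ is typical, then with probability at least $3c$ no defect of $\pi'$ of the first two kinds involves $Y$. To see this, we make the choices in order. With probability at least $3/4$, the vertex $y_0$ is ordinary, satisfies (b), and all $\pi(y_j)$ are popular. By (a) and the counting lemma, with probability at least $d_1^{\Delta+1}d^{\Delta^2}/2$ we then have the following: $\pi(z_0)\in C(x)$, the vertices $\pi(z_j)$ with $j\ge1$ lie in the sets $S_{y_j}$ and span the edges required by $H[N(y_0)]$, and each $z_j$ is linked to $\pi(y_j)$. Finally, each $z'_j$ is suitable with probability at least $d^{2\Delta}/40$.

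It remains to count the $\pi\in\Omega(O)$ with $\pi(x)=u$ for which $\pi'$ contains some $\alpha\in\cA$ that involves $Y$. We have $\pi'\in\Omega(O\cup Y)$ and $(y_0,u)\in\pi'$. Apply~\eqref{eq:spread} to $\alpha\cup\{(y_0,u)\}$. By~\eqref{eq:local}, the number in question is at most
\[
c^{-3\Delta-4}Z\Big(\frac Km\cdot\frac{3\Delta+4}\kappa
+\sum_{\alpha\ni(y_0,u)}(K/m)^{|\alpha|}\Big).
\]
Averaging over $y_0$ and using~\eqref{eq:local} at $u$, we see that its expectation is $O(Z/(\kappa m))$.

If no defect of $\pi'$ involves $Y$, then every defect of $\pi'$ is a defect of $\pi$ that does not contain $(x,u)$. So $\pi'\in\Omega(O\setminus\{o\})$. Sum over the at most $10m$ pairs $(x,u)$ that contain $o$. The expected number of $\pi\in\Omega(O)$ that are moved into $\Omega(O\setminus\{o\})$ is at least
\[
3c\cdot\tfrac34Z-O(Z/\kappa)>cZ.
\]
On the other hand, for each pair $(x,u)$, a given $\pi'$ can be reached only if $y_0=\pi'^{-1}(u)$, which has probability $1/|V_i|$. There are $|V_i|$ pairs, so the same expectation is at most $|\Omega(O\setminus\{o\})|$. This is the required contradiction.
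\end{proof}

\end{document}
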